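\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathtools,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\Z{\mathbf{Z}}
\newcommand\Q{\mathbf{Q}}
\newcommand\R{\mathbf{R}}
\newcommand\CC{\mathbf{C}}
\newcommand\F{\mathbf{F}}
\newcommand\E{\mathbf{E}}
\newcommand\Fb{\overline{F}}
\newcommand\Gh{\widehat{G}}
\newcommand\eps{\varepsilon}
\newcommand\En{\mathrm{E}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\begin{document}

\title[Many sums or many products]{Many sums or many products in large characteristic}
\author{Claude}
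\date{Autonomous unpublished manuscript}

\begin{abstract}
Bourgain and Chang showed that, for any $b$, there is a $k$ such that every finite set $A$ of integers has at least $|A|^b$ sums or products of $k$ elements. We study this phenomenon in an arbitrary field of fixed characteristic $p$, for large sets $A$ which do not concentrate on a dilate of a finite subfield. We prove:
\begin{enumerate}
\item A Bourgain--Chang theorem with exponent $b \gg \log p/\log\log p$, and so with any prescribed exponent once $p$ is large;
\item A ``few sums, many products'' theorem for $k$-fold products with the essentially optimal exponent $k-\eps$, for large $p$;
\item A lower bound, with exponent linear in $k$, for the $k$-fold product set of a polynomially dense subset of an $\F_q$-subspace, for large $q$.
\end{enumerate}
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction and statement of results}

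\emph{Notation.} For a finite subset $A$ of a field $F$, we write $kA$ and $A^{(k)}$ for the sets of sums and of products of $k$ elements of $A$. A \emph{dilate} of a subfield $K$ is a set $cK$ with $c \in F^\times$. Both $X \ll Y$ and $X = O(Y)$ mean that $|X|/Y$ is bounded, and $X \asymp Y$ means $X \ll Y \ll X$. Logarithms are natural.

\subsection{Iterated sums and products}

Erd\H{o}s and Szemer\'edi~\cite{es} asked how large $\max(|kA|,|A^{(k)}|)$ must be. For $A \subseteq \Z$, Bourgain and Chang~\cite{bc} proved a lower bound $|A|^b$ in which $b \to \infty$ with $k$, and P\'alv\"olgyi and Zhelezov~\cite{pz} obtained $b \gg \log k/\log\log k$. An unbounded exponent over $\CC$ follows from work of Mudgal~\cite{mudgal} and the weak polynomial Freiman--Ruzsa theorem~\cite{ggmt}; see~\cite{hms} for an extension to algebraic groups. Bloom, Sawin, Schildkraut and Zhelezov~\cite{bssz} have shown that over $\R$ the exponent is $O(\log k/\log\log k)$.

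These lower bounds depend on prime factorisation or on the subspace theorem, neither of which is available in a finite field. There the theory begins with Bourgain, Katz and Tao~\cite{bkt}. For $k=2$, Li and Roche-Newton~\cite{lrn} obtained the exponent $12/11-o(1)$ in all finite fields, for sets which avoid dilates of subfields, and Bloom and Jones~\cite{bj} obtained $6/5-o(1)$ in $\F_q((t))$. Lewko's recent Szemer\'edi--Trotter theorem~\cite{lewko} gives $49/38-o(1)$ in characteristic $p$ when $|A| \leq p^{1/3}$. For sets that are large compared with $p$, we know of no earlier result that gives an exponent above $2$ in general finite fields, for any $k$.

\subsubsection*{Many sums or many products}
Our first result shows that every exponent is attained in large characteristic, and that finite subfields are the only obstruction.

\begin{theorem}\label{thm-bc}
For every prime $p \geq 17$ there is $k = k(p)$, and for every $0<\eta \leq 1$ there is $C = C(p,\eta)$, with the following property. Let $F$ be a field of characteristic $p$ and let $A \subseteq F$ be finite, with $|A| \geq C$. Suppose that $|A \cap cK| \leq |A|^{1-\eta}$ for every dilate of a subfield $K$ with $|K| \leq |A|^C$. Then
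\[ \max\bigl(|kA|,|A^{(k)}|\bigr) \geq |A|^b, \qquad b \coloneqq \frac{\eta \log p}{32 \log\log p}. \]
\end{theorem}

A hypothesis on subfields is necessary, since the conclusion fails if $A \subseteq cK$ with $|K|<|A|^b$. No assumption is made on $F$ itself. It may be infinite, or it may have subfields of many sizes comparable to $|A|$. If $F$ is finite, $|A|$ may be as large as a fixed power of $|F|$.

\begin{remark*}
The exponent grows with $p$. We do not prove that it tends to infinity with $k$ for a fixed $p$, and the theorem says nothing about subsets of $\F_p$. Both of these problems are left open.
\end{remark*}

\subsubsection*{Few sums, many products}
Elekes and Ruzsa~\cite{er} showed that a set of reals with very small sumset has $|A^{(2)}| \geq |A|^{2-\eps}$. The corresponding question over other fields is discussed in~\cite{mprrs}. In large characteristic we obtain the right exponent for any number of factors.

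\begin{theorem}\label{thm-fsmp}
Let $k \geq 2$ and $0<\eps<1$. For every prime $p \geq p_0(k,\eps)$ there are $\delta, C>0$ with the following property. Let $F$ have characteristic $p$, and let $A \subseteq F$ be finite, with $|A| \geq C$ and $|A+A| \leq |A|^{1+\delta}$. Suppose that $|A \cap cK| \leq |A|^\delta$ for every dilate of a subfield $K$ with $|K| \leq |A|^C$. Then $|A^{(k)}| \geq |A|^{k-\eps}$.
\end{theorem}

\subsection{Products of subsets of subspaces}

Both theorems follow from the polynomial Freiman--Ruzsa theorem and an inequality for subsets of subspaces, which holds in every characteristic. If $\F_q \subseteq F$ and $M \geq 1$, put
\[ \Lambda_M(A) \coloneqq \max\bigl\{ |A \cap cK| : c \in F^\times,\ \F_q \subseteq K \subseteq F,\ [K:\F_q] \leq M \bigr\}. \]

\begin{theorem}\label{thm-main}
For $k \geq 2$ and $0<\eps<1$ there is $C = C(k,\eps) \geq 1$ such that the following holds. Let $F$ be a field containing $\F_q$, let $V \subseteq F$ be an $\F_q$-subspace of dimension $d$, and let $A \subseteq V \setminus \{0\}$ be non-empty. Then for every real $T$ with $k \leq T \leq q$ we have
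\[ |A^{(k)}| \geq (T/k)^{k(\rho-\eps d)}, \qquad \rho \coloneqq \frac{\log\bigl(|A|/(T^d \Lambda_{Cd}(A))\bigr)}{\log((q+1)/T)}. \]
\end{theorem}

The point is that $q$ need not be large in terms of $d$. Here is a more transparent special case.

\begin{corollary}\label{cor-main}
For $k \geq 2$ and $0<\eps<1$ there is $C \geq 1$ such that, if $V,A$ are as above, $q \geq k^{k/\eps}$ and $\Lambda_{Cd}(A) \leq |V|^{-\theta}|A|$ with $0 \leq \theta \leq 1$, then $|A^{(k)}| \geq |V|^{k\theta^2/4-\eps}$.
\end{corollary}

\subsubsection*{Plan of the paper}
We use the Frobenius conjugates of an element as coordinates, so that $V$ becomes a linear space and multiplication becomes the group law of a torus. In Section~\ref{sec-var} we replace $A$ by an irreducible variety $W$. Lower bounds for dimensions of products of $W$ then give lower bounds for $|A^{(k)}|$. In Section~\ref{sec-val} we use valuations to show that these dimensions grow linearly modulo a Frobenius-invariant subtorus of dimension $O(d)$. Such a subtorus is described by a set of roots of unity, and need not come from a subfield. In Section~\ref{sec-energy} we study these sets, and in Section~\ref{sec-sub} we show that a single subfield can take the place of the subtorus. The results above are deduced in Section~\ref{sec-final}. Appendix~\ref{app} lists the standard facts that we need.

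\section{From sets to varieties}\label{sec-var}

Until the end of Section~\ref{sec-sub}, let $V,A,k,T$ be as in Theorem~\ref{thm-main}, and suppose that $F = \F_{q^D}$ is finite. Varieties are taken over the algebraic closure $\Fb$. A basis $v_1,\dots,v_d$ identifies $V$ with $\F_q^d \subseteq \Fb^d$. Put $G \coloneqq \Z/D\Z$, and define linear forms
\[ \ell_x(u) \coloneqq \sum_{j=1}^d v_j^{q^x} u_j \qquad (x \in G). \]
Thus $\ell_x(a) = a^{q^x} \neq 0$ for $a \in A$.

For an irreducible variety $X \subseteq \Fb^d$ define
\[ R(X) \coloneqq \frac{1}{\deg X} \sum_{a \in A} \mult_a X. \]
Ratios of this kind are familiar from the theory of Seshadri constants. By~\eqref{mult-deg} we have $R(X) \leq |A \cap X|$. When $R(X)>0$, let $\mu_X$ be the probability measure with $\mu_X(a)$ proportional to $\mult_a X$ for $a \in A$. Its support is $A \cap X$.

\begin{lemma}\label{lem-cut}
Suppose that $R(X)>0$, that the polynomial $f$ does not vanish identically on $X$, and that $\lambda \coloneqq \E_{a \sim \mu_X} \ord_a f$ is positive. Then $X \cap \{f=0\}$ has a component $X'$, of dimension $\dim X-1$, with $R(X') \geq \lambda R(X)/\deg f$.
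\end{lemma}
\begin{proof}
In the notation of~\eqref{bezout},
\[ \sum_i n_i R(X_i) \deg X_i \geq \lambda R(X) \deg X \geq \frac{\lambda R(X)}{\deg f} \sum_i n_i \deg X_i. \qedhere \]
\end{proof}

Among the irreducible varieties satisfying
\begin{equation}\label{rich}
R(W) \geq |A|\, T^{\dim W-d},
\end{equation}
of which $\Fb^d$ is one, fix $W$ of least dimension. Write $\mu \coloneqq \mu_W$. By Lemma~\ref{lem-cut} and minimality,
\begin{equation}\label{sz}
\E_{a \sim \mu} \ord_a f \leq \frac{\deg f}{T} \quad \text{whenever $f$ is not identically zero on $W$.}
\end{equation}

Raising coefficients to the power $q^s$ is an automorphism of $\Fb[u_1,\dots,u_d]$. It sends $\ell_x$ to $\ell_{x+s}$, and it sends the ideal of $W$ to that of a \emph{conjugate} variety $W^{(s)}$. It preserves degrees, and orders of vanishing at points of $\F_q^d$. Hence~\eqref{sz} holds for every conjugate of $W$, with the same measure $\mu$.

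The bound~\eqref{sz} has the form of the multiplicity Schwartz--Zippel lemma of Dvir, Kopparty, Saraf and Sudan~\cite{dkss}. The next proof follows their method.

\begin{lemma}\label{lem-interp}
Let $W_1,\dots,W_k$ be conjugates of $W$. Suppose that some $g$ of the functions
\[ \pi_x(w_1,\dots,w_k) \coloneqq \ell_x(w_1)\cdots\ell_x(w_k) \qquad (x \in G) \]
are algebraically independent on $W_1 \times \dots \times W_k$. Then $|A^{(k)}| \geq (T/k)^g$.
\end{lemma}
\begin{proof}
Let $f$ be a non-zero polynomial on $(\Fb^d)^k$, of degree at most $m$ in each of the $k$ blocks of variables. Fix $w \in W_1$ and $z \in (\Fb^d)^{k-1}$. Some Hasse derivative $\partial f$ of order $\ord_{(w,z)} f$ is non-zero at $(w,z)$. The polynomial $h(u) \coloneqq \partial f(u,z)$ is then not identically zero on $W_1$, and $\ord_{(a,z)} f \leq \ord_{(w,z)} f + \ord_a h$ for all $a$. So~\eqref{sz} gives
\[ \E_{a \sim \mu} \ord_{(a,z)} f \leq \ord_{(w,z)} f + m/T. \]
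Applying this to each block in turn, we find that
\begin{equation}\label{sz-k}
\E_{\mathbf{a} \sim \mu^{\otimes k}} \ord_{\mathbf{a}} f \leq km/T
\end{equation}
provided that $f$ is non-zero at some point of $W_1 \times \dots \times W_k$.

We may assume that $g \geq 1$. Let $\pi$ be the $g$-tuple of independent functions. Since $\pi_x(a_1,\dots,a_k) = (a_1\cdots a_k)^{q^x}$, we have $|\pi(A^k)| \leq |A^{(k)}|$. Take any $\lambda>|A^{(k)}|^{1/g}$. For large $n$,
\[ \binom{\lfloor \lambda n \rfloor+g}{g} > |A^{(k)}| \binom{n-1+g}{g}, \]
so there is a non-zero polynomial $P$ of degree at most $\lambda n$ which vanishes to order at least $n$ on $\pi(A^k)$. By independence, \eqref{sz-k} applies to $f = P \circ \pi$, and it gives $n \leq k\lambda n/T$. Hence $\lambda \geq T/k$.
\end{proof}

Next we show how $W$ detects concentration on a subfield.

\begin{lemma}\label{lem-conc}
Let $m \mid D$, and let $t$ be the transcendence degree of the functions $y_x \coloneqq \ell_{x+m}/\ell_x$, $x \in G$, on $W$. Then some dilate of $\F_{q^m}$ contains at least $|A|\,T^{-d} (T/(q+1))^t$ elements of $A$.
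\end{lemma}
\begin{proof}
If $X$ is irreducible and $R(X)>0$, then no $\ell_x$ vanishes identically on $X$. Let $t_X$ be the transcendence degree of the $y_x$ on $X$. We show by induction on $t_X$ that some dilate of $\F_{q^m}$ contains at least $R(X)(q+1)^{-t_X}$ elements of $A$. This suffices, by~\eqref{rich} and the bound $t \leq \dim W$.

If $t_X=0$ then $y_0(a) = a^{q^m-1}$ is constant on $A \cap X$, so this set lies in one dilate. Now suppose that $t_X>0$. The identities $y_{x+1}=y_x^q$ cannot all hold on $X$, for they imply $y_x^{q^D}=y_x$. So for some $x$ the polynomial
\[ \ell_{x+m+1}\ell_x^q - \ell_{x+1}\ell_{x+m}^q \]
is not identically zero on $X$. It has degree $q+1$ and vanishes on $A$, so Lemma~\ref{lem-cut} gives $X'$ with $R(X') \geq R(X)/(q+1)$. Consider the map $(y_x)_{x \in G}$, defined where no $\ell_x$ vanishes. The closure of the image of $X'$ satisfies $y_{x+1}=y_x^q$, and so is a proper subvariety of the irreducible closure of the image of $X$. Thus $t_{X'}<t_X$, which closes the induction.
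\end{proof}

Let $L$ be the function field of $W$. From now on we regard the $\ell_x$ as elements of $L^\times$. For $X \subseteq G$, let $\rk X$ be the dimension of the $\Fb$-span of $\{\ell_x : x \in X\}$. Note that $\rk G \leq d$. Although $W$ need not be defined over $\F_q$, this rank is symmetric.

\begin{lemma}\label{lem-rank}
The function $\rk$ is translation-invariant. If $X$ lies in a coset of a subgroup $G' \leq G$, then $\rk X \geq (|X|/|G'|)\rk G'$.
\end{lemma}
\begin{proof}
Since $T>1$, the bound~\eqref{sz} shows that a linear form vanishes on $W$ if and only if it vanishes on $A \cap W$. The latter condition is unchanged on raising coefficients to the power $q$, and the first claim follows. For the second, assume that $X \subseteq G'$, and let $B \subseteq G'$ index a basis for the span of $\{\ell_x : x \in G'\}$. Then $\rk X \geq |X \cap (B+s)|$ for each $s \in G'$, and we average over $s$.
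\end{proof}

\section{Valuations and an invariant subspace}\label{sec-val}

For $n \in \Z^G$ write $\ell^n \coloneqq \prod_x \ell_x^{n(x)}$. Given a subspace $U \subseteq \Q^G$, put
\[ L_U \coloneqq \Fb(\ell^n : n \in U \cap \Z^G), \qquad t(U) \coloneqq \operatorname{trdeg}(L_U/\Fb). \]
The field $L_{U+U'}$ is algebraic over the compositum of $L_U$ and $L_{U'}$. Hence $t$ is increasing and subadditive, and $t(U+U')-t(U)$ can only decrease when $U$ is enlarged. Also $t(U) \leq \dim U$.

Identify the dual group $\Gh$ with $\frac1D\Z/\Z$. Call $S \subseteq \Gh$ \emph{rational} if it is invariant under multiplication by $(\Z/D\Z)^\times$. Subgroups are rational, as are Boolean combinations of rational sets. Since $\Q[G]$ is a product of cyclotomic fields, the translation-invariant subspaces of $\Q^G$ are exactly the spaces $U_S$ of functions with Fourier support in a rational set $S$. We have $\dim U_S=|S|$ and $U_S^\perp = U_{\Gh \setminus S}$. We write $P_U$ for orthogonal projection to $U$, and abbreviate $t(U_S)$ and $P_{U_S}$ to $t(S)$ and $P_S$.

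The aim of this section is the following bound.

\begin{proposition}\label{prop-torus}
For $0<\eps<1$ there is a rational set $S$ with $|S| \leq kd/\eps$ and
\[ |A^{(k)}| \geq (T/k)^{k(t(\Gh \setminus S)-\eps d)}. \]
\end{proposition}

We compute transcendence degrees by means of valuations, in the manner of Bieri and Groves~\cite{bg}. For a valuation $\nu \colon L^\times \to \Gamma$ trivial on $\Fb$, where $\Gamma$ is any ordered abelian group, define
\[ N_\nu \coloneqq \{ x \mapsto \lambda(\nu(\ell_x)) : \lambda \in \operatorname{Hom}(\Gamma,\Q) \} \subseteq \Q^G. \]
An integer vector $n$ is orthogonal to $N_\nu$ exactly when $\nu(\ell^n)=0$. Let $\tau_s$ denote translation by $s$ on $\Q^G$, so $\tau_s f(x) = f(x-s)$, and let $\mathcal{N}$ be the family of all the spaces $\tau_s N_\nu$.

\begin{lemma}\label{lem-val}
The following hold.
\begin{enumerate}[label={\textup{(\roman*)}}]
\item For each $\nu$, there is a partition of $G$ into at most $d$ cells on which all functions in $N_\nu$ are constant. In particular $\dim N_\nu \leq d$.
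\item For each subspace $U$ we have $t(U) = \max_\nu \dim P_U N_\nu$.
\item If $N_1,\dots,N_k \in \mathcal{N}$, then $|A^{(k)}| \geq (T/k)^{\dim(N_1+\dots+N_k)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Elements with distinct valuations are linearly independent over $\Fb$. So $\nu(\ell_x)$ takes at most $d$ values, which gives (i).

The dimension of $P_U N_\nu$ is the rank of the group $\{\nu(\ell^n) : n \in U \cap \Z^G\}$. This is at most $t(U)$, because elements with $\Z$-independent valuations are algebraically independent. For equality, choose a transcendence basis of $L_U$ consisting of monomials $\ell^n$, and a valuation giving its elements $\Z$-independent values. This proves (ii).

For (iii), conjugation shows that each $N_i$ is the space attached to a valuation $\nu_i$ on the function field $L_i$ of a conjugate $W_i$ of $W$. Let $g \coloneqq \dim \sum_i N_i$, and choose $I \subseteq G$ of size $g$ such that restriction $\sum_i N_i \to \Q^I$ is bijective. Then the vectors $(\nu_1(\ell^n),\dots,\nu_k(\ell^n))$, $n \in \Z^I$, are distinct. By Lemma~\ref{lem-interp}, it suffices to show that the tensors $\ell^n \otimes \dots \otimes \ell^n$, $n \in \Z^I$, are linearly independent in $L_1 \otimes_{\Fb} \dots \otimes_{\Fb} L_k$.

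Given a non-trivial relation, let $n$ index the term whose vector of valuations is lexicographically least. Choose $\Fb$-linear functionals $\phi_i$ on $L_i$ with $\phi_i(\ell^n)=1$ which vanish on $\{h : \nu_i(h)>\nu_i(\ell^n)\}$. Then $\phi_1 \otimes \dots \otimes \phi_k$ kills every term but the chosen one, a contradiction.
\end{proof}

To pass from $\mathcal{N}$ to an invariant subspace we take the largest minimiser of a submodular function. For closely related results on almost invariant subspaces, see Wagner~\cite{wagner} and Kazhdan and Polishchuk~\cite{kp}.

\begin{proof}[Proof of Proposition~\ref{prop-torus}]
Let $g_j$ be the largest dimension of a sum of $j$ members of $\mathcal{N}$, with $g_0=0$. Choose $0 \leq j<k$ with $g_{j+1}-g_j \leq g_k/k$, and let $U_0$ be a sum attaining $g_j$. Then $\dim U_0 \leq kd$, and
\begin{equation}\label{increment}
\dim(N+\tau_s U_0)-\dim U_0 \leq g_k/k \qquad (N \in \mathcal{N},\ s \in G).
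\end{equation}
For subspaces $U \subseteq \Q^G$, define
\[ \Psi(U) \coloneqq \E_{s \in G}\dim(U+\tau_s U_0) - \dim U_0 - (1-\eps)\dim U. \]
This function takes finitely many values, is translation-invariant, and satisfies $\Psi(U+U')+\Psi(U \cap U') \leq \Psi(U)+\Psi(U')$. So the sum of two minimisers is a minimiser. The largest minimiser $U$ is therefore translation-invariant, say $U=U_S$. From
\[ \eps\dim U-\dim U_0 \leq \Psi(U) \leq \Psi(0)=0 \]
we get $|S| \leq kd/\eps$.

Let $N \in \mathcal{N}$, and put $h \coloneqq \dim(N+U)-\dim U = \dim P_{U^\perp}N$. By~\eqref{increment},
\[ 0 \leq \Psi(U+N)-\Psi(U) \leq g_k/k-(1-\eps)h. \]
As $h \leq d$, this gives $h \leq g_k/k+\eps d$. Hence $t(\Gh \setminus S) \leq g_k/k+\eps d$ by Lemma~\ref{lem-val}(ii), and Lemma~\ref{lem-val}(iii) completes the proof.
\end{proof}

\section{Rational sets and additive energy}\label{sec-energy}

Let $\En(S)$ be the number of solutions to $\xi_1+\xi_2=\xi_3+\xi_4$ in $S$. For $H \leq \Gh$, let $H^\perp \leq G$ be its annihilator, which has index $|H|$. Write $e(\alpha) \coloneqq e^{2\pi i\alpha}$. We first show that a rational set can have large energy only because of a subgroup.

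\begin{lemma}\label{lem-energy}
Let $S \subseteq \Gh$ be rational and non-empty, with $\En(S) \geq \kappa|S|^3$. Then there is $H \leq \Gh$ with $|H| \ll |S|$ and $|S \cap H| \gg |S|$, the implied constants depending only on $\kappa$.
\end{lemma}
\begin{proof}
Take $\xi_0$ and $Q = H_0+\{\sum_{i=1}^r n_i\xi_i : |n_i| \leq M_i\}$ as in Theorem~\ref{thm-gr}. Let $\zeta \coloneqq \xi_0+\zeta_1-\zeta_2$, where $\zeta_1,\zeta_2$ are independent and uniform on $Q$. Each point of $\xi_0+Q$ has probability at least $2^{-r}/|Q|$, so $\zeta \in S$ with probability $\gg 1$. Let $u$ be uniform on $(\Z/D\Z)^\times$ and independent of $\zeta$. Put $\psi(x) \coloneqq \E\, e(xu\zeta)$ for $x \in G$. By Parseval's identity,
\[ \E_x |\psi(x)| \leq \E_x |\E\, e(x\zeta_1)|^2 = 1/|Q| \ll 1/|S|. \]
Since $S$ is rational, $u\zeta \in S$ with probability $\gg 1$, so Parseval and Cauchy--Schwarz give $\E_x|\psi(x)|^2 \gg 1/|S|$. It follows that for some $c \gg 1$ the set $X \coloneqq \{x : |\psi(x)| \geq c\}$ has density $\gg 1/|S|$.

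If $\alpha \in \Gh$ has order $n$, the formula for Ramanujan sums gives $|\E_u e(u\alpha)| \leq 1/\varphi(n)$. So if $x \in X$, then $x\zeta$ has order $O(1)$ with probability at least $c/2$. Hence $x\zeta$ takes some single value with probability $\gg 1$, and the same must be true of each of its independent summands. One summand is uniform on $xH_0$. Another is $n_i x\xi_i$, with $n_i$ uniform on $\{-M_i,\dots,M_i\}$, and this takes each value with probability at most $|\langle x\xi_i \rangle|^{-1}+(2M_i+1)^{-1}$. Thus there are positive integers $B,M=O(1)$ such that $Bx \in H_1^\perp$ for all $x \in X$, where $H_1$ is generated by $H_0$ and the $\xi_i$ with $M_i \geq M$.

As $G$ is cyclic, $X$ therefore has density at most $B/|H_1|$, and so $|H_1| \ll |S|$. The set $\xi_0+Q$ meets $O(1)$ cosets of $H_1$, so some coset $\xi+H_1$ contains $\gg |S|$ elements of $S$. By rationality, so does each coset $u\xi+H_1$. There are $\varphi(n)$ of these, where $n$ is the order of $\xi$ modulo $H_1$. Hence $n=O(1)$, and we take $H \coloneqq H_1+\langle \xi \rangle$.
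\end{proof}

In the next two lemmas we consider a sequence of groups $G$ and of parameters $d \to \infty$. Asymptotic notation refers to this sequence.

\begin{lemma}\label{lem-decomp}
Let $S \subseteq \Gh$ be rational with $|S|=O(d)$, and fix $\eps>0$. Along a subsequence there are a fixed $s \geq 0$ and subgroups $H_1,\dots,H_s \leq \Gh$ such that
\[ |H_i| \asymp d, \qquad |H_i \cap H_j|=o(d) \quad (i \neq j), \]
and $S \setminus \bigcup_i H_i$ is a disjoint union of rational sets $S',S''$ with $\En(S')=o(d^3)$ and $|S''| \leq \eps d$.
\end{lemma}
\begin{proof}
Put $S_0 \coloneqq S$. For $j \geq 1$, choose a subgroup $H_j$ maximising
\[ w_j \coloneqq \frac{|S_{j-1} \cap H_j|^2}{d|H_j|}, \]
and put $S_j \coloneqq S_{j-1} \setminus H_j$. The $w_j$ are non-increasing in $j$, and $dw_j \leq |S_{j-1} \setminus S_j|$, so $w_j=O(1/j)$. Pass to a subsequence on which $w_j \to w_j^*$ and $|S_j|/d \to \beta_j$ for each $j$. If $w_j^*>0$ then $|H_j| \asymp d$.

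If some $w_j^*$ vanishes, let $s$ be least with $w_{s+1}^*=0$, and put $S' \coloneqq S_s$. Otherwise choose $s$ with $\beta_s<\lim_j \beta_j+\eps$, and put $S' \coloneqq S_J$, where $J \to \infty$ so slowly that $|S_J|/d \to \lim_j\beta_j$. In either case $S'' \coloneqq S_s \setminus S'$ eventually has size at most $\eps d$, and $\max_H |S' \cap H|^2/|H|=o(d)$. If $\En(S') \gg d^3$ along a subsequence, then $|S'| \asymp d$ there, and Lemma~\ref{lem-energy} contradicts this last estimate. So $\En(S')=o(d^3)$.

Finally, if $|H_i \cap H_j| \gg d$ along a subsequence for some $i<j \leq s$, we replace this pair by $H_i+H_j$, which has size $\asymp d$, and delete its elements from $S'$ and $S''$. This can happen at most $s$ times.
\end{proof}

We will need to restrict functions to a small proportion of the cosets of the $H_i^\perp$ without losing information. Give $\CC^G$ the inner product $\E_x f(x)\overline{g(x)}$. We identify functions with multiplication operators, and extend projections to $\CC^G$. For $J \subseteq \{1,\dots,s\}$ write $H_J \coloneqq \sum_{i \in J}H_i$.

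\begin{lemma}\label{lem-sample}
Let the $H_i$ be as above. Fix $I \subseteq \{1,\dots,s\}$ and $0<\alpha<1$. Let $Z \subseteq \Gh$ be rational, with $|Z|=O(d)$ and
\begin{equation}\label{few-pairs}
\#\{(\xi,\xi') \in Z^2 : \xi-\xi' \in H_J\}=o(d|H_J|) \qquad (\emptyset \neq J \subseteq I).
\end{equation}
Then there are sets $\Omega_i \subseteq G$, $i \in I$, each a union of at most $2\alpha|H_i|$ cosets of $H_i^\perp$, such that $\Omega \coloneqq \bigcap_{i \in I}\Omega_i$ satisfies the Hilbert--Schmidt bound
\begin{equation}\label{hs}
\|P_Z(1_\Omega-\alpha^{|I|})P_Z\|_{\mathrm{HS}}^2=o(d).
\end{equation}
Consequently, uniformly for subspaces $M \subseteq U_Z$,
\begin{equation}\label{trace}
\tr(P_M 1_\Omega) \geq \alpha^{|I|}\dim M-o(d).
\end{equation}
\end{lemma}
\begin{proof}
If $I$ is empty then $\Omega=G$ and there is nothing to prove. Otherwise put each coset of $H_i^\perp$ into $\Omega_i$ with probability $\alpha$, all choices being independent. The bounds on the numbers of cosets hold with probability $1-o(1)$. We have
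\[ \E\, 1_\Omega(x)1_\Omega(y)=\prod_{i \in I}\bigl(\alpha^2+(\alpha-\alpha^2)1_{H_i^\perp}(x-y)\bigr). \]
On expanding the product, we see that the Fourier coefficients of $h \coloneqq 1_\Omega-\alpha^{|I|}$ satisfy
\[ \E|\widehat{h}(\xi)|^2 \leq \sum_{\emptyset \neq J \subseteq I} \frac{1_{H_J}(\xi)}{|H_J|}. \]
The left side of~\eqref{hs} is $\sum_{\xi,\xi' \in Z}|\widehat{h}(\xi-\xi')|^2$, which has mean $o(d)$ by~\eqref{few-pairs}. So Markov's inequality gives~\eqref{hs}. Then~\eqref{trace} follows by Cauchy--Schwarz, as $\|P_M\|_{\mathrm{HS}}^2=\dim M=O(d)$.
\end{proof}

\section{From rational sets to subgroups}\label{sec-sub}

We can now replace the set $S$ of Proposition~\ref{prop-torus} by a subgroup.

\begin{proposition}\label{prop-sub}
For $B,\eps>0$ there is $C=C(B,\eps) \geq 1$ with the following property. If $S \subseteq \Gh$ is rational and $|S| \leq Bd$, then there is $H \leq \Gh$ with $|H| \leq Cd$ and
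\begin{equation}\label{goal}
t(\Gh \setminus H) \leq t(\Gh \setminus S)+4\eps d.
\end{equation}
\end{proposition}
\begin{proof}
Suppose not, and take a sequence of counterexamples with $C \to \infty$, in which all data other than $B,\eps$ may vary. It is enough to find, along a subsequence, subgroups of size $O(d)$ satisfying~\eqref{goal}. If $d$ is bounded along a subsequence, then the elements of $S$ have bounded order there, and we can take the subgroup that they generate. So assume that $d \to \infty$, and apply Lemma~\ref{lem-decomp}.

Put $Y \coloneqq \Gh \setminus \bigcup_i H_i$, and partition $\bigcup_i H_i$ into rational sets $Z_i \subseteq H_i$. Functions in $U_{Z_i}$ are constant on cosets of $H_i^\perp$. Likewise, if $\delta_x$ is the indicator function of $x \in G$, then $P_{Z_i}\delta_x$ depends only on $x+H_i^\perp$.
\vspace*{8pt}

\noindent\emph{Step 1: removing the part of small energy.} We claim that
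\begin{equation}\label{step1}
t(Y) \leq t(\Gh \setminus S)+2\eps d+o(d).
\end{equation}
Choose $\nu$ with $\dim P_Y N_\nu=t(Y)$, and let $N'$ be the kernel of $P_{Y \setminus S'}$ on $N_\nu$. Since $Y \setminus S' \subseteq (\Gh \setminus S) \cup S''$, Lemma~\ref{lem-val}(ii) gives
\begin{equation}\label{step1a}
t(Y) = \dim P_{Y \setminus S'}N_\nu+\dim P_{S'}N' \leq t(\Gh \setminus S)+\eps d+\dim P_{S'}N'.
\end{equation}
Apply Lemma~\ref{lem-sample} with $Z=S'$, $I=\{1,\dots,s\}$ and a fixed $\alpha$ satisfying $2\alpha\sum_i|H_i| \leq \eps d$. Condition~\eqref{few-pairs} holds because, by Cauchy--Schwarz, its left side is at most $(\En(S')|H_J|)^{1/2}$, and $|H_J| \gg d$.

Let $N''$ consist of those $f \in N'$ for which $P_{Z_i}f$ vanishes on $\Omega_i$ for every $i$. It has codimension at most $\eps d$ in $N'$. By~\eqref{step1a}, it remains to show that $M \coloneqq P_{S'}N''$ has dimension $o(d)$.

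Let $X_1,\dots,X_n$, where $n \leq d$, be the non-empty intersections of $\Omega$ with the cells of Lemma~\ref{lem-val}(i). Let $\gamma_j \coloneqq |X_j|/|G|$, and let $\Pi$ be the orthogonal projection to the span of the $1_{X_j}$. Each $f \in N''$ agrees with $P_{S'}f$ on $\Omega$. So each $g \in M$ is constant on every $X_j$, that is, $\Pi g=1_\Omega g$. By~\eqref{trace},
\[ \alpha^s\dim M-o(d) \leq \tr(P_M\Pi) \leq \tr(P_{S'}\Pi)=\sum_j \gamma_j^{-1}\langle P_{S'}1_{X_j},1_{X_j}\rangle. \]
The operator $P_{S'}$ is convolution with $\sum_{\xi \in S'}e(\xi x)$, whose $L^4$-norm is $\En(S')^{1/4}$. By H\"older's inequality, $\|P_{S'}1_{X_j}\|_\infty \leq \En(S')^{1/4}\gamma_j^{3/4}$. So the last sum is at most
\[ \En(S')^{1/4}\sum_j\gamma_j^{3/4} \leq (d\,\En(S'))^{1/4}=o(d). \]
This proves~\eqref{step1}.

If $t(\Gh) \leq t(Y)+\eps d$ along a subsequence, then $H=\{0\}$ eventually satisfies~\eqref{goal}. So assume otherwise. Then $s \geq 1$, and after relabelling and passing to a subsequence we have
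\begin{equation}\label{large-part}
t(Y \cup Z_1) \geq t(Y)+\eps d/s.
\end{equation}
We will show that $H=H_1$ satisfies~\eqref{goal}. Call the cosets of $H_1^\perp$ \emph{blocks}. By Lemma~\ref{lem-rank}, all blocks have the same rank $r$.
\vspace*{8pt}

\noindent\emph{Step 2: the rank $r$ is bounded.} Apply Lemma~\ref{lem-sample} afresh, with $Z=H_1$, $I=\{2,\dots,s\}$ and a fixed $\alpha$ satisfying $2\alpha\sum_i|H_i| \leq \eps d/(2s)$. The left side of~\eqref{few-pairs} is now $|H_1||H_1 \cap H_J|$. This is $o(d|H_J|)$, since for any $j \in J$ we have $[H_J:H_1 \cap H_J] \geq [H_j:H_1 \cap H_j] \to \infty$.

The operator in~\eqref{hs} is diagonal with respect to the indicator functions of the blocks, so~\eqref{hs} reads
\[ \sum_{\text{blocks } X}\Bigl(\frac{|X \cap \Omega|}{|X|}-\alpha^{s-1}\Bigr)^2=o(d). \]
Hence all but $o(d)$ blocks $X$ are \emph{good}, in the sense that $|X \cap \Omega| \geq \frac12\alpha^{s-1}|X|$. For each good block choose a point $x_X \in X \cap \Omega$.

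Let $U$ be the span of $U_Y$ and the vectors $P_{Z_i}\delta_x$ with $i \geq 2$ and $x \in \Omega_i$. There are at most $\eps d/(2s)$ such vectors, so
\begin{equation}\label{tu}
t(U) \leq t(Y)+\eps d/(2s).
\end{equation}
For $x \in \Omega$ we have $\delta_x-P_{Z_1}\delta_x \in U$. This has two consequences. First, if $X$ is good and $x \in X \cap \Omega$, then $\delta_x-\delta_{x_X} \in U$, and so
\begin{equation}\label{line}
\ell_x \in L_U \cdot \ell_{x_X}.
\end{equation}
Second, the span of $U$ and the $\delta_{x_X}$ contains a subspace of $U_{Y \cup Z_1}$ of codimension $o(d)$. By~\eqref{large-part} and~\eqref{tu}, the $\ell_{x_X}$ therefore have transcendence degree at least $\eps d/(2s)-o(d)$ over $L_U$.

In particular, for large $d$ there are at least $\eps d/(3s)$ good blocks $X$ for which the $\ell_{x_X}$ are linearly independent over $L_U$. By~\eqref{line}, the $\Fb$-spans of the corresponding sets $\{\ell_x : x \in X \cap \Omega\}$ form a direct sum. Lemma~\ref{lem-rank} now gives
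\[ d \geq \rk G \geq \frac{\eps d}{3s}\cdot\frac{\alpha^{s-1}}{2}\cdot r, \]
so $r=O(1)$.
\vspace*{8pt}

\noindent\emph{Step 3: removing the other subgroups.} Put $Z \coloneqq (H_2 \cup \dots \cup H_s) \setminus H_1$, so that $\Gh \setminus H_1$ is the disjoint union of $Y$ and $Z$. Each coset of $H_1$ contains at most $\sum_{j \geq 2}|H_1 \cap H_j|=o(d)$ elements of $Z$. So we may apply Lemma~\ref{lem-sample} a third time, with $I=\{1\}$. By Step 2, we can take a fixed $\alpha$ with $2\alpha|H_1|r \leq \eps d$.

Let $U'$ be the space of functions which are supported on $\Omega$ and have sum zero on every block. The $\ell_x$, $x \in \Omega$, span a space of dimension at most $2\alpha|H_1|r$, so $t(U') \leq \eps d$. Now $U_{\Gh \setminus H_1}$ consists of all functions with sum zero on every block, so it contains $U_Y+U'$. Let $M$ be the orthogonal complement of $U_Y+U'$ in it. A function in $M$ lies in $U_Z$ and is constant on each block in $\Omega$, and hence vanishes on $\Omega$. Thus $\tr(P_M1_\Omega)=0$, and~\eqref{trace} gives $\dim M=o(d)$. Therefore
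\[ t(\Gh \setminus H_1) \leq t(Y)+\eps d+o(d). \]
Together with~\eqref{step1}, this gives~\eqref{goal} for large $d$.
\end{proof}

\section{Product sets and the sum-product estimates}\label{sec-final}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Suppose first that $F$ is finite. Apply Propositions~\ref{prop-torus} and~\ref{prop-sub} with $\eps/5$ in place of $\eps$, and with $B=5k/\eps$. We obtain a subgroup $H$ of order $m \leq Cd$, where $C=C(k,\eps)$, such that
\[ |A^{(k)}| \geq (T/k)^{k(t(\Gh \setminus H)-\eps d)}. \]
Here $m \mid D$ and $H^\perp=mG$, so $U_{\Gh \setminus H}$ is spanned by the vectors $\delta_{x+m}-\delta_x$. Thus $t(\Gh \setminus H)$ is the number $t$ in Lemma~\ref{lem-conc}. That lemma gives $\Lambda_{Cd}(A) \geq |A|T^{-d}(T/(q+1))^t$, which is to say that $t \geq \rho$.

For general $F$ we specialise. Consider the $\F_q$-algebra generated by $V$, the inverses of the non-zero elements of $V$, and the inverses of the non-zero elements of the form $(a/a')^{q^m}-a/a'$ with $a,a' \in A$ and $1 \leq m \leq Cd$. Its quotient by a maximal ideal is a finite field, by the Nullstellensatz. The quotient map is injective on $V$, and it increases neither $|A^{(k)}|$ nor $\Lambda_{Cd}(A)$. So the finite case applies.
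\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-main}]
We may assume that $k\theta^2/4>\eps$. Then $\theta/2 \geq \eps/k$, so $T \coloneqq q^{\theta/2} \geq k$. Since $(q+1)/T \leq q$, we have $\rho \geq \theta d/2$. Also $T/k \geq q^{\theta/2-\eps/k}$. Theorem~\ref{thm-main}, with $\eps/k$ in place of $\eps$, gives $|A^{(k)}| \geq |V|^{k(\theta/2-\eps/k)^2} \geq |V|^{k\theta^2/4-\eps}$.
\end{proof}

For the remaining results we need the polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao, which rests on the entropic formulation and the fibring inequality of~\cite{gmt}.

\begin{theorem}[{\cite[Theorem 1.1]{ggmt2}}]\label{thm-pfr}
For each prime $p$ there is $C_p \geq 1$ such that any finite non-empty subset $X$ of an $\F_p$-vector space with $|X+X| \leq M|X|$ is covered by at most $(2M)^{C_p}$ cosets of a subspace of size at most $|X|$.
\end{theorem}

In the next two proofs $N \coloneqq |A|$. By taking $C$ large, we may assume that $N$ is large in terms of the other parameters. We may also assume that the subfield hypothesis covers every subfield arising in Theorem~\ref{thm-main}, since these have size $|V|^{O(1)}=N^{O(1)}$.

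\begin{proof}[Proof of Theorem~\ref{thm-bc}]
We may assume that $b>1$. Put
\[ T \coloneqq p^{\eta/(8b)}=(\log p)^4, \qquad k_0 \coloneqq \lfloor T/3 \rfloor. \]
Then $64 \leq T \leq p$ and $k_0 \geq T/4$. Let $k \coloneqq 2^J$, where $J$ is the least integer with $J \geq C_p\log p$ and $2^J \geq k_0$. This depends only on $p$, and $C_pb/J \leq \eta/8$.

Suppose that $|kA| \leq N^b$. For some $0 \leq j<J$, the iterated sumset $X \coloneqq 2^jA$ satisfies $|X+X| \leq N^{b/J}|X|$. It contains a translate of $A$. By Theorem~\ref{thm-pfr}, $A$ is covered by at most $N^{\eta/4}$ cosets of a subspace of size at most $N^b$. Let $V$ be the span of the coset containing most elements of $A$, let $d \coloneqq \dim V$, and let $A' \coloneqq (A \cap V) \setminus \{0\}$. Then
\[ |A'| \geq N^{1-\eta/2}, \qquad p^d \leq pN^b \leq N^{2b}. \]

Apply Theorem~\ref{thm-main} to $A'$, with $q=p$, with $k_0$ factors and with $\eps=\eta/(16b)$. We have $T^d \leq N^{\eta/4}$ and $(p+1)/T \leq p$. So the subfield hypothesis gives
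\[ \rho \geq \frac{\eta\log N}{4\log p}, \qquad \text{while} \qquad \eps d \leq \frac{\eta\log N}{8\log p}. \]
As $T/k_0 \geq 3$ and $k \geq k_0$, we conclude that
\[ \log|A^{(k)}| \geq k_0\,\frac{\eta\log N}{8\log p} \geq \frac{\eta(\log p)^3}{32}\log N \geq b\log N. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-fsmp}]
Put $\gamma \coloneqq \eps/(7k)$, and take $p$ so large that $p^\gamma \geq k$ and $1/p \leq \gamma^2\log p$. Put $\delta \coloneqq \gamma^2/(2C_p+1)$. Applying Theorem~\ref{thm-pfr} to $A$, we obtain as before a subspace $V$, of dimension $d$ say, and a set $A' \subseteq (A \cap V) \setminus \{0\}$ with
\[ |A'| \geq N^{1-2C_p\delta}, \qquad |V| \leq pN \leq N^{1+\gamma^2}. \]
Hence $|A'|/N^\delta \geq N^{1-\gamma^2} \geq |V|^{1-2\gamma^2}$. Apply Theorem~\ref{thm-main} to $A'$, with $T=p^{1-\gamma}$ and with $\gamma$ in place of $\eps$. Then
\[ \rho \geq \frac{(\gamma-2\gamma^2)d\log p}{\gamma\log p+1/p} \geq \frac{1-2\gamma}{1+\gamma}\,d \geq (1-3\gamma)d. \]
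Since $T/k \geq p^{1-2\gamma}$ and $|V| \geq N^{1-\gamma^2}$, it follows that
\[ |A^{(k)}| \geq |V|^{k(1-2\gamma)(1-4\gamma)} \geq N^{k(1-7\gamma)}=N^{k-\eps}. \qedhere \]
\end{proof}

\appendix

\section{Standard facts}\label{app}

\subsubsection*{Degrees and multiplicities}
Let $X$ be an irreducible affine variety over an algebraically closed field. Its degree is that of its projective closure. We write $\mult_a X$ for the Hilbert--Samuel multiplicity of $X$ at $a$, which is a positive integer for $a \in X$ and is zero otherwise. One has
\begin{equation}\label{mult-deg}
\mult_a X \leq \deg X.
\end{equation}
For a non-zero polynomial $f$, the order $\ord_a f$ is the least degree of a monomial in $f(a+u)$. Equivalently, it is the least order of a Hasse derivative of $f$ which is non-zero at $a$. A Hasse derivative of order $n$ lowers $\ord_a$ by at most $n$.

If $f$ is not identically zero on $X$, then it cuts out a cycle $\sum_i n_iX_i$ on $X$. Here the $X_i$ are the components of $X \cap \{f=0\}$, all of dimension $\dim X-1$, and the $n_i$ are positive integers. The global and local B\'ezout inequalities state that
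\begin{equation}\label{bezout}
\begin{gathered}
\sum_i n_i\deg X_i \leq \deg f\cdot\deg X, \\
\sum_i n_i\mult_a X_i \geq \ord_a f\cdot\mult_a X.
\end{gathered}
\end{equation}
See~\cite[Sections 8.4 and 12.4]{fulton}.

\subsubsection*{Valuations}
If $y_1,\dots,y_t \in L$ are algebraically independent over $\Fb$, then taking the lexicographically least exponent of a polynomial defines a valuation $\Fb(y_1,\dots,y_t)^\times \to \Z^t$. By Chevalley's theorem it extends to $L$, possibly with a larger value group. This is the valuation used in Lemma~\ref{lem-val}(ii).

\subsubsection*{Sets of large energy}
The following statement combines three results: the Balog--Szemer\'edi--Gowers theorem~\cite[Section 2.5]{tv}, the Green--Ruzsa theorem~\cite{gr}, and the fact that a coset progression lies in a proper one of comparable size~\cite{tv-john}.

\begin{theorem}\label{thm-gr}
Let $S$ be a non-empty subset of a finite abelian group with $\En(S) \geq \kappa|S|^3$. Then there are an element $\xi_0$, a subgroup $H_0$ and a set
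\[ Q=H_0+\{n_1\xi_1+\dots+n_r\xi_r : n_i \in \Z,\ |n_i| \leq M_i\}, \]
where the $M_i$ are non-negative integers, such that $r \ll 1$,
\[ |Q|=|H_0|\prod_i(2M_i+1) \ll |S| \qquad \text{and} \qquad |S \cap (\xi_0+Q)| \gg |S|. \]
The implied constants depend only on $\kappa$.
\end{theorem}

\begin{thebibliography}{99}

\bibitem{bg} R. Bieri and J. R. J. Groves, \emph{The geometry of the set of characters induced by valuations}, J. Reine Angew. Math. \textbf{347} (1984).

\bibitem{bj} T. F. Bloom and T. G. F. Jones, \emph{A sum-product theorem in function fields}, Int. Math. Res. Not. (2014).

\bibitem{bssz} T. F. Bloom, W. Sawin, C. Schildkraut and D. Zhelezov, \emph{The sum-product conjecture is false for real numbers}, arXiv:2605.28781.

\bibitem{bc} J. Bourgain and M.-C. Chang, \emph{On the size of $k$-fold sum and product sets of integers}, J. Amer. Math. Soc. \textbf{17} (2004).

\bibitem{bkt} J. Bourgain, N. Katz and T. Tao, \emph{A sum-product estimate in finite fields, and applications}, Geom. Funct. Anal. \textbf{14} (2004).

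\bibitem{dkss} Z. Dvir, S. Kopparty, S. Saraf and M. Sudan, \emph{Extensions to the method of multiplicities, with applications to Kakeya sets and mergers}, SIAM J. Comput. \textbf{42} (2013).

\bibitem{er} G. Elekes and I. Z. Ruzsa, \emph{Few sums, many products}, Studia Sci. Math. Hungar. \textbf{40} (2003).

\bibitem{es} P. Erd\H{o}s and E. Szemer\'edi, \emph{On sums and products of integers}, Studies in Pure Mathematics, Birkh\"auser, 1983.

\bibitem{fulton} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem{ggmt} W. T. Gowers, B. Green, F. Manners and T. Tao, \emph{On a conjecture of Marton}, Ann. of Math. \textbf{201} (2025).

\bibitem{ggmt2} W. T. Gowers, B. Green, F. Manners and T. Tao, \emph{Marton's conjecture in abelian groups with bounded torsion}, arXiv:2404.02244.

\bibitem{gmt} B. Green, F. Manners and T. Tao, \emph{Sumsets and entropy revisited}, Random Structures Algorithms \textbf{66} (2025).

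\bibitem{gr} B. Green and I. Z. Ruzsa, \emph{Freiman's theorem in an arbitrary abelian group}, J. Lond. Math. Soc. \textbf{75} (2007).

\bibitem{hms} J. Harrison, A. Mudgal and H. Schmidt, \emph{Uniform sum-product phenomenon for algebraic groups and Bremner's conjecture}, arXiv:2603.06483.

\bibitem{kp} D. Kazhdan and A. Polishchuk, \emph{Almost invariant subspaces and operators}, preprint, 2021.

\bibitem{lewko} M. Lewko, \emph{A Szemer\'edi--Trotter theorem in arbitrary fields}, arXiv:2609.27023.

\bibitem{lrn} L. Li and O. Roche-Newton, \emph{An improved sum-product estimate for general finite fields}, SIAM J. Discrete Math. \textbf{25} (2011).

\bibitem{mudgal} A. Mudgal, \emph{An Elekes--R\'onyai theorem for sets with few products}, Int. Math. Res. Not. (2024).

\bibitem{mprrs} B. Murphy, G. Petridis, O. Roche-Newton, M. Rudnev and I. D. Shkredov, \emph{New results on sum-product type growth over fields}, Mathematika \textbf{65} (2019).

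\bibitem{pz} D. P\'alv\"olgyi and D. Zhelezov, \emph{Query complexity and the polynomial Freiman--Ruzsa conjecture}, Adv. Math. \textbf{392} (2021).

\bibitem{tv} T. Tao and V. Vu, \emph{Additive combinatorics}, Cambridge University Press, 2006.

\bibitem{tv-john} T. Tao and V. Vu, \emph{John-type theorems for generalized arithmetic progressions and iterated sumsets}, Adv. Math. \textbf{219} (2008).

\bibitem{wagner} F. O. Wagner, \emph{Almost invariant families}, Bull. London Math. Soc. \textbf{30} (1998).

\end{thebibliography}

\end{document}
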